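\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theo}{Theorem}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{example}[theo]{Example}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\SSS}{{\mathbb{S}}}
\newcommand{\ZZ}{{\mathbb{Z}}}

\begin{document}
\title[Right equivalence]{Topological right equivalence of normal hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In~\cite{Ki} King compared two ways of saying that holomorphic germs
\[f,g:(\CC^n,O)\to(\CC,0)\]
are topologically the same. They have the same {\em embedded topological type} if a germ of homeomorphism of $(\CC^n,O)$ takes the zero set $V(f)$ to $V(g)$. They are {\em topologically right equivalent} if a germ of homeomorphism $\Phi$ satisfies $g\circ\Phi=f$. King proved that, for isolated singularities and $n\neq 3$, the first relation implies that $f$ is topologically right equivalent to $g$ or to its complex conjugate $\overline g$. The case $n=3$ is due to Perron~\cite{Pe} and Saeki~\cite{Sa}. Thus at an isolated singularity the zero set determines the position of all the nearby levels.

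Does this remain true for non-isolated singularities? To our knowledge the question has stayed open. L\^e~\cite{Le} showed that the embedded topological type of an irreducible germ determines the homotopy type of its Milnor fibre. Parusi\'nski~\cite{Pa} classified the germs in two variables, reduced or not, up to topological right equivalence. Fern\'andez de Bobadilla~\cite{FdB2} constructed right equivalences within families which are equisingular at a $1$-dimensional critical set. In the isolated case it is enough to identify two fibred links and to pass to a limit at one point. In general the identifications of the nearby levels have to converge along the whole critical set, and by~\cite{FdB1} the Milnor fibration does not even determine the embedded topological type.

We answer the question for all normal hypersurfaces, whatever the dimension of their critical set, and for all irreducible hypersurfaces after the addition of one variable:
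\begin{enumerate}
\item If $V(f)$ and $V(g)$ are normal and have the same embedded topological type, then $f$ is topologically right equivalent to $g$ or to $\overline g$. For $n\geq 4$ the equivalence can be chosen to agree on $V(f)$ with the given homeomorphism (see Theorem~\ref{main}).
\item If $V(f)$ and $V(g)$ are irreducible and have the same embedded topological type, then $f+z^2$ is topologically right equivalent to $g+z^2$ or to its conjugate (see Theorem~\ref{stable}).
\end{enumerate}
Here the equations are reduced. In at most three variables a normal hypersurface has an isolated singularity, so the new cases are $n\geq 4$ in the first statement and $n\geq 3$ in the second.

Normality is used only because it makes all the local Milnor fibres simply connected. Without it our method meets obstructions from algebraic $K$-theory and pseudoisotopy theory, and we leave the following case undecided:\\

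\noindent\textbf{Question.} {\it Does the first statement hold for irreducible hypersurfaces which are not normal?}\\

Right equivalence, unlike the embedded topological type, is obviously respected by operations on functions such as the Thom--Sebastiani sum. The first statement therefore allows one to apply these operations to topological types. It also turns homeomorphisms of projective pairs into right equivalences of homogeneous polynomials (see Section~\ref{secexamples}).

The proof measures every homeomorphism by how far it moves points after they have been specialised to the zero set. In Section~\ref{secdouble} we replace the germs by functions on a closed manifold, and in Section~\ref{sectube} we construct the specialisation map. Section~\ref{secmodel} gives a polyhedral model for it. With this model we show in Section~\ref{secsqueeze} that a small automorphism of the Milnor fibration can be deformed into an arbitrarily small one. This is an elementary result, valid for any germ. In Section~\ref{seccompare} we use Quinn's controlled versions of the $h$-cobordism and pseudoisotopy theorems to find arbitrarily small isomorphisms between the fibrations of $f$ and $g$. In Section~\ref{secright} we join them into a continuous family, which is the required equivalence.

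\subsection{Terminology}
Manifolds are topological unless they are said to be smooth. We write $B_\epsilon\subset\CC^n$ and $D_r\subset\CC$ for the closed ball and the closed disc centred at the origin. We put $\SSS^1=\RR/\ZZ$ and normalise $\arg$ accordingly. Simply connected spaces are non-empty and path connected.

Let $(Y,d)$ be a compact metric space and let $u:A\to Y$ and $v:B\to Y$ be continuous. The {\em size} of a map $\varphi:A\to B$ is $\sup_x d(v(\varphi(x)),u(x))$. Size is subadditive under composition, and a homeomorphism has the same size as its inverse. A homotopy with values in $B$ has {\em diameter less than $\delta$} if the image under $v$ of each of its tracks has diameter less than $\delta$. A map between spaces over $\SSS^1$ is {\em fibred} if it commutes with the projections to $\SSS^1$.

\section{Doubling the Milnor ball}
\label{secdouble}

Let $f:(\CC^n,O)\to(\CC,0)$ be a non-zero germ, with $n\geq 2$. Take a Whitney stratification of $V(f)$ which satisfies Thom's condition $a_f$ (see~\cite{Hi}). Choose $\epsilon>0$ such that $f$ is defined near $B_\epsilon$, has there no critical value other than $0$, and such that every sphere of radius at most $\epsilon$ is transverse to the strata. Define
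\[X_f:=\{(x,s)\in\CC^n\times\RR:|x|^2+s^2=\epsilon^2\},\qquad p_f(x,s):=f(x),\qquad Y_f:=p_f^{-1}(0).\]
The germ of $p_f$ at the pole $(O,\epsilon)$ is identified with $f$ by the coordinate $x$. By the conic structure theorem~\cite{BV}, the pair $(X_f,Y_f)$ is the suspension of the embedded link of $V(f)$.

\begin{lema}
\label{global}
A germ of homeomorphism of $(\CC^n,O)$ taking $V(f)$ to $V(g)$ is the germ at the pole of a homeomorphism of pairs $(X_f,Y_f)\to(X_g,Y_g)$.
\end{lema}
\begin{proof}
This is the uniqueness of open cone neighbourhoods~\cite{Kw}, and we recall the argument. Removing the opposite poles leaves two open cones $C$ and $C'$. All the maps below respect the subcones given by the zero sets, and their complements. After composing with a radial embedding which is the identity near the vertex, we can represent the germ by an open embedding $e:C\to C'$.

Let $K\subset C$ and $K'\subset C'$ be compact. Denote by $C'_b$ the closed cone of radius $b$, and choose $b$ with $C'_{2b}\subset e(C)$. Let $\alpha_0$ be a compactly supported radial homeomorphism of $C$ such that $e\alpha_0(K)\subset C'_b$. Extend $e\alpha_0e^{-1}$ by the identity to a homeomorphism $\alpha$ of $C'$. Let $\beta$ be a radial homeomorphism of $C'$ which fixes $C'_b$ pointwise and satisfies $\beta(C'_{2b})\supset\alpha(K')$. Then $\alpha^{-1}\beta\alpha e$ is an open embedding which agrees with $e$ on $K$ and whose image contains $K'$.

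We iterate along compact exhaustions of $C$ and $C'$, including in each $K$ the preimage of the previous $K'$. The limit is a homeomorphism $C\to C'$ with the given germ. It extends to the one-point compactifications.
\end{proof}

A reduced germ $f$ defines a normal hypersurface if and only if its critical set has dimension at most $n-3$. In that case we choose $\epsilon$ so that this bound holds near $B_\epsilon$.

\begin{lema}
\label{localfibres}
Suppose that $f$ is reduced and $V(f)$ is normal. Every point of $Y_f$ has arbitrarily small open neighbourhoods $\Omega$ in $X_f$ such that $\Omega\cap p_f^{-1}(c)$ is simply connected for all sufficiently small $c\neq 0$.
\end{lema}
\begin{proof}
By Kato and Matsumoto~\cite{KM} the Milnor fibre of a germ in $n$ variables with critical set of dimension $k$ is $(n-k-2)$-connected. So the Milnor fibres of $f$ at all the points of $V(f)\cap B_\epsilon$ are simply connected. It suffices to see that the germ of $p_f$ at $(x,s)\in Y_f$ is topologically right equivalent to the germ of $f$ at $x$. This is clear if $s\neq 0$.

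Put $\varrho(x):=|x|^2$. By condition $a_f$ and transversality, for small $r$ and $\eta$ the pair $(f,\varrho)$ is a proper Thom mapping from $\{|f|<r,\ |\varrho-\epsilon^2|<\eta\}$ to the product of a disc and an interval. Thom's second isotopy lemma~\cite{GWPL} parametrises this set by a homeomorphism $\Psi(y,t)$, with $y\in\partial B_\epsilon\cap\{|f|<r\}$ and $|t-\epsilon^2|<\eta$, such that
\[f(\Psi(y,t))=f(y),\qquad \varrho(\Psi(y,t))=t.\]
The map $(y,s)\mapsto(\Psi(y,\epsilon^2-s^2),s)$ parametrises $X_f$ near $Y_f\cap\{s=0\}$, and in this parametrisation $p_f$ is again $f(y)$.
\end{proof}

\section{The Milnor tube and its specialisation}
\label{sectube}

We drop the index $f$. Given $r>0$ put $E(r):=\{|p|=r\}$. The construction which follows is the usual one of \L ojasiewicz~\cite{Lo}.

\begin{lema}
\label{transport}
For $r_0$ small enough, the spaces $N:=p^{-1}(D_{r_0})$ and $E:=E(r_0)$ have the following properties.
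\begin{enumerate}
\item The map $\arg p:E\to\SSS^1$ is a smooth fibre bundle. Its fibre $F:=p^{-1}(r_0)$ is a closed manifold of dimension $2n-2$.
\item There is a retraction $\rho:N\setminus Y\to E$ preserving $\arg p$, such that $(\rho,|p|)$ is a homeomorphism onto $E\times(0,r_0]$. We call the fibres of $\rho$ {\em rays}.
\item There is a retraction $\sigma:N\to Y$ which is constant on each ray.
\item Fix a metric on $Y$. Given $L,\gamma>0$ there is a flow $\Theta_t$ on $E$, covering the unit speed rotation of $\SSS^1$, such that for $|t|\leq L$ the size of $\Theta_t$ with respect to $\sigma$ is less than $\gamma$.
\end{enumerate}
\end{lema}
\begin{proof}
We claim that there is $c>0$ such that, at the points of $X\setminus Y$ close to $Y$ and for $|\lambda|=1$, the restriction of the covector $\mathrm{Re}(\lambda\,df)$ to the tangent space of $X$ has norm at least $c\|df\|$. Otherwise a sequence of unit covectors $\mathrm{Re}(\lambda\,df)/\|df\|$ would converge to a conormal of $X$ at some $(x,s)\in Y$. Let $S$ be the stratum through $x$. By condition $a_f$ the limit would vanish on $T_xS\times\RR$. This is impossible, since $X$ is transverse to $S\times\RR$.

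The \L ojasiewicz inequality gives $\|df\|\geq c'|f|^\theta$ near $V(f)\cap B_\epsilon$, with $c'>0$ and $0<\theta<1$. Hence $p$ is a proper submersion over a small punctured disc, and the lift of a vector $v\in\CC$ orthogonal to the fibres has norm at most $|v|\,|p|^{-\theta}/(cc')$. Parallel transport along the radii gives (1) and (2). The part of a ray inside $\{|p|\leq r\}$ has length $O(r^{1-\theta})$. So the rays converge uniformly to points of $Y$, and this defines $\sigma$.

Transport along $t$ turns of the circle of radius $r$ is a flow on $E(r)$ which moves points by $O(|t|r^{1-\theta})$. We carry it to $E$ by means of $\rho$. Since $\sigma$ is uniformly continuous and $\sigma\rho=\sigma$, it satisfies (4) when $r$ is small.
\end{proof}

Sizes in $E$ and $F$ are always taken with respect to $\sigma$.

\section{A polyhedral model of the fibre}
\label{secmodel}

The restriction of $p$ to the compact semianalytic set $p^{-1}([0,r_0])$ is real valued. By Shiota's theorem~\cite{Sh}, a continuous subanalytic function on a compact subanalytic set is affine on the simplices of some finite triangulation. Let $K$ be such a triangulation. Since $p\geq 0$, the set $Y$ is a full subcomplex. Let $Z$ be the full subcomplex spanned by the remaining vertices. Define
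\[M:=\bigcup\{A\times B:\ A\in Y,\ B\in Z,\ A*B\in K\}\subset Y\times Z,\]
and let $\pi:M\to Y$ be the projection. If $0<c<\min p|_Z$ the formula
\[\iota_c(y,w):=\Big(1-\frac{c}{p(w)}\Big)y+\frac{c}{p(w)}\,w\]
defines a homeomorphism $\iota_c:M\to p^{-1}(c)$. These maps converge uniformly to $\pi$ as $c\to 0$. Therefore the homeomorphisms $j_c:=\rho\iota_c:M\to F$ satisfy
\begin{equation}
\label{approx}
\sigma j_c\longrightarrow\pi\qquad\text{uniformly as }c\to 0.
\end{equation}

Let $b_1,\ldots,b_\nu$ be the barycentric coordinates of $Y$, and put $a_i:=b_i/\max_jb_j$. The map $(a_1,\ldots,a_\nu)$ identifies $Y$ with the set of points of $[0,1]^\nu$ whose largest coordinate is $1$ and whose non-zero coordinates index a simplex of $Y$. From now on we use the metric
\[d(y,y'):=\max_i|a_i(y)-a_i(y')|,\]
and we regard the $a_i$ also as functions on $M$. Whether a point $(y,w)$ belongs to $M$ depends on $y$ only through the set of its non-zero coordinates. Consequently, for each $i$, an increasing homeomorphism $z$ of $[0,1]$ acts on $M$ by replacing $a_i$ with $z(a_i)$ and leaving $w$ and the other $a_j$ unchanged.

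Recall that a surjection $u:A\to B$ of compact metric spaces is {\em $UV^1$} if every neighbourhood $U$ of a point of $B$ contains a neighbourhood $U'$ of that point such that any map of a sphere of dimension $0$ or $1$ into $u^{-1}(U')$ is null-homotopic in $u^{-1}(U)$.

\begin{lema}
\label{uv}
Suppose that $f$ is reduced and $V(f)$ is normal. Then the maps
\[(\sigma,\arg p):E\to Y\times\SSS^1,\qquad \sigma:F\to Y,\qquad \pi:M\to Y\]
are $UV^1$, and the fibres of $\pi$ are simply connected.
\end{lema}
\begin{proof}
Let $U$ be an open neighbourhood of $y$ in $Y$, and let $J$ be an open arc around $\theta_0\in\SSS^1$. Choose $\Omega$ as in Lemma~\ref{localfibres} with $\overline\Omega\subset\sigma^{-1}(U)$, and a neighbourhood $U'$ of $y$ in $Y$ whose closure lies in $\Omega$. Let $A_r\subset E(r)$ be the set swept by $\Omega\cap p^{-1}(re^{2\pi i\theta_0})$ under circular transport over $J$. For small $r$ it is simply connected. The radial and circular transports involved move points by amounts which tend to $0$ with $r$. Hence, for small $r$, the set $\rho(A_r)$ contains the preimage of $U'\times J$ and is contained in that of $U\times J$. In particular the image of the first map is dense, so the map is surjective, and it is $UV^1$.

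For the other two maps use the sets $\rho(\Omega\cap p^{-1}(c))$ and $\iota_c^{-1}(\Omega\cap p^{-1}(c))$, with $c>0$ small. Finally, a fibre of $\pi$ is a compact polyhedron, so it is a retract of $\pi^{-1}(U)$ for small $U$. The $UV^1$ property then shows that it is simply connected.
\end{proof}

\section{Squeezing}
\label{secsqueeze}

In this section $f$ is arbitrary. Results which deform small homeomorphisms into smaller ones go back to \v{C}ernavski\u{\i}~\cite{Ch}, Edwards and Kirby~\cite{EK} and Siebenmann~\cite{Si}. Controlled versions were given by Quinn~\cite{Q2} and Hughes~\cite{Hu}. We need one with a singular control space, with parameters and without stabilisation, and we prove it directly. The splicing of conjugates used below is a variant of the wrapping arguments in that literature.

For a homeomorphism $\psi$ of $M$ put $\|\psi\|_j:=\sup|a_j\circ\psi-a_j|$. Its size with respect to $\pi$ is $\|\psi\|:=\max_j\|\psi\|_j$. The group of homeomorphisms of $M$ carries the uniform topology.

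\begin{lema}
\label{onecoordinate}
Fix an index $i$ and an integer $m\geq 2$. There is a continuous deformation $\psi\mapsto\psi_s$, $s\in[0,1]$, defined on the homeomorphisms with $\|\psi\|_i\leq 1/60$, such that
\[\psi_0=\psi,\qquad \|\psi_1\|_i\leq \frac{3}{10m},\qquad \|\psi_s\|_j\leq 10\|\psi\|_j\quad\text{for all $j$ and $s$}.\]
\end{lema}
\begin{proof}
Write $a:=a_i$, and let the increasing homeomorphisms of $[0,1]$ act on $M$ through this coordinate. Put $\psi^z:=z^{-1}\psi z$. If $z$ has slope at least $1/2$ everywhere then
\begin{equation}
\label{conjugate}
\|\psi^z\|_i\leq 2\|\psi\|_i,\qquad \|\psi^z\|_j=\|\psi\|_j\quad (j\neq i).
\end{equation}

Put $\ell:=1/(10m)$ and $c_k:=10k\ell$. For $0\leq k\leq m-1$ let $J_k:=[c_{k-1},c_{k+2}]\cap[0,1]$. Let $\beta_k:[0,1]\to[0,1]$ be the continuous function which rises affinely from $0$ to $1$ on $J_k$ and is constant on either side of it. Define
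\[z_k(t):=\frac{t+\beta_k(t)}{2}.\]
Then $z_k\leq z_{k-1}$, and the slope of $z_k$ is at least $1/2$ everywhere and at least $1/(60\ell)$ on $J_k$. For $1\leq k\leq m-1$ let $u_k$ be the function which rises in the same way on $[c_k,c_k+\ell]$, and define
\[y_k:=(1-u_k)z_k+u_kz_{k-1}.\]
Since $u_k'\,(z_{k-1}-z_k)\geq 0$, the slope of $y_k$ is at least the smaller of the slopes of $z_k$ and $z_{k-1}$. So it is at least $1/2$ everywhere and at least $1/(60\ell)$ on $J_{k-1}\cap J_k=[c_{k-1},c_{k+1}]$.

Let $(w,J)$ be one of the pairs $(z_k,J_k)$ or $(y_k,[c_{k-1},c_{k+1}])$, and let $\chi=(\psi^w)^{\pm 1}$. If $[t,t+\ell]\subset J$ then $w(t+\ell)-w(t)\geq 1/60\geq\|\psi\|_i$, and therefore
\begin{equation}
\label{barrier}
a(x)\leq t\ \Rightarrow\ a(\chi x)\leq t+\ell,\qquad a(x)\geq t+\ell\ \Rightarrow\ a(\chi x)\geq t.
\end{equation}
In particular $\chi$ changes $a(x)$ by at most $\ell$ whenever $[a(x)-\ell,a(x)+\ell]\cap[0,1]\subset J$.

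The function $y_k$ agrees with $z_k$ on $[0,c_k]$ and with $z_{k-1}$ on $[c_k+\ell,1]$. Together with~(\ref{barrier}) this shows that
\begin{align*}
A_k&:=(\psi^{y_k})^{-1}\psi^{z_k}&&\text{is the identity on }\{a\leq c_k-\ell\},\\
B_k&:=\psi^{z_{k-1}}(\psi^{y_k})^{-1}&&\text{is the identity on }\{a\geq c_k+2\ell\}.
\end{align*}
For $0\leq l\leq m-1$ define
\[\Pi_l:=\psi^{z_0}A_1\cdots A_l=B_1\cdots B_l\,\psi^{z_l}.\]
We evaluate $\Pi_l$ at a point $x$, distinguishing three cases.

If $a(x)\leq 5\ell$, every $A_k$ fixes $x$, and $\Pi_l(x)=\psi^{z_0}(x)$.

If $|a(x)-c_k|\leq 5\ell$ with $1\leq k\leq l$, we write
\[\Pi_l=B_1\cdots B_{k-1}\,C_k\,A_{k+1}\cdots A_l,\qquad C_k:=\psi^{z_{k-1}}(\psi^{y_k})^{-1}\psi^{z_k}.\]
The factors $A_{k+1},\ldots,A_l$ fix $x$. Each of the three factors of $C_k$ then changes $a$ by at most $\ell$. Thus $a(C_kx)\geq c_k-8\ell=c_{k-1}+2\ell$, and $B_1,\ldots,B_{k-1}$ fix $C_kx$. Hence $\Pi_l(x)=C_k(x)$.

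If $a(x)\geq c_l+5\ell$ then $a(\psi^{z_l}x)\geq c_l+4\ell$ by~(\ref{barrier}), and $\Pi_l(x)=\psi^{z_l}(x)$.

So at each point $\Pi_l$ agrees with a product of at most three conjugates of $\psi^{\pm1}$, and~(\ref{conjugate}) gives $\|\Pi_l\|_j\leq 6\|\psi\|_j$ for all $j$. For $l=m-1$ the third case concerns $a(x)\geq 1-5\ell$, and $J_{m-1}=[1-20\ell,1]$. In all three cases $a$ then changes by at most $3\ell$, that is, $\|\Pi_{m-1}\|_i\leq 3\ell$.

It remains to join $\psi$ to $\Pi_{m-1}$. We join $\psi$ to $\Pi_0$ by the maps $\psi^z$, where $z$ runs along the segment from the identity to $z_0$. We join $\Pi_{l-1}$ to $\Pi_l$ by the maps $\Pi_{l-1}(\psi^y)^{-1}\psi^{z_l}$, where $y$ runs along the segment from $z_l$ to $y_l$. All these functions have slope at least $1/2$, so along the path the $j$-th size is at most $(6+2+2)\|\psi\|_j$. The path is given by fixed words in $\psi$, and hence depends continuously on it.
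\end{proof}

Put $C:=10^\nu$. Applying the lemma for $i=1,\ldots,\nu$ in turn, with $m$ large, we obtain:

\begin{lema}
\label{allcoordinates}
Given $\gamma>0$ there is a continuous deformation $\mathcal D_s$, $s\in[0,1]$, defined on the homeomorphisms of $M$ with $\|\psi\|\leq 1/(60C)$, such that
\[\mathcal D_0\psi=\psi,\qquad\|\mathcal D_s\psi\|\leq C\|\psi\|,\qquad\|\mathcal D_1\psi\|\leq\gamma.\]
\end{lema}

\begin{prop}
\label{squeeze}
Let $0<\delta\leq 1/(180C^2)$ and let $\Psi$ be a fibred homeomorphism of $E$ of size less than $\delta$. For every $\eta>0$ there is an isotopy from $\Psi$ to a homeomorphism of size less than $\eta$, through fibred homeomorphisms of size at most $4C^2\delta$.
\end{prop}
\begin{proof}
Choose $\gamma<\min\{\delta/10,\eta/(7C)\}$. By Lemma~\ref{transport} and~(\ref{approx}) we can choose $\Theta$ and $c$ so that the map
\[G:M\times[0,1]\to E,\qquad G(x,t):=\Theta_t j_c(x),\]
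satisfies $d(\sigma G(x,t),\pi(x))<\gamma$. It identifies $E$ with the mapping torus of $T:=j_c^{-1}\Theta_1j_c$, and $\|T\|\leq 2\gamma$. By the formula $\Psi G(x,t)=G(\psi_tx,t)$, fibred homeomorphisms of $E$ correspond to paths $(\psi_t)_{t\in[0,1]}$ of homeomorphisms of $M$ such that
\begin{equation}
\label{twisted}
\psi_1=T^{-1}\psi_0T.
\end{equation}
The size of $\Psi$ and $\max_t\|\psi_t\|$ differ by at most $2\gamma$. For the given $\Psi$ we have $\|\psi_t\|\leq 2\delta$.

We first make the endpoints small. Take $\mathcal D$ from Lemma~\ref{allcoordinates} and put $\alpha_s:=\mathcal D_s\psi_0$. At time $s$ consider the path which runs backwards along $\alpha|_{[0,s]}$, then along $\psi$, and then along $T^{-1}\alpha|_{[0,s]}T$. Suitably parametrised, these paths form a homotopy which starts at $\psi$, preserves~(\ref{twisted}), and consists of homeomorphisms of size at most $2C\delta+4\gamma\leq 3C\delta$. Both endpoints of the last path $\psi'$ have size at most $5\gamma$.

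Since $3C\delta\leq 1/(60C)$, we can apply $\mathcal D$ to the whole of $\psi'$. The square $\mathcal D_s\psi'_t$ gives a homotopy with fixed endpoints from $\psi'$ to the path which runs along $\mathcal D_s\psi'_0$, then along $\mathcal D_1\psi'_t$, and then backwards along $\mathcal D_s\psi'_1$. The sizes are at most $3C^2\delta$ in the square and at most $5C\gamma$ along the last path. Back in $E$ these bounds become $3C^2\delta+2\gamma\leq 4C^2\delta$ and $5C\gamma+2\gamma<\eta$.
\end{proof}

\section{Comparison of two Milnor tubes}
\label{seccompare}

\subsection{Two theorems of Quinn}
We use the following special cases of the controlled $h$-cobordism and pseudoisotopy theorems.

\begin{theo}[{\cite[Theorem 2.7]{Q1}}]
\label{hcob}
Let $Y$ be a compact polyhedron with a metric, and let $P$ be a point or a circle. Let $A$ be a closed manifold of dimension at least $5$, and let $(u,v):A\to Y\times P$ be a $UV^1$ map. For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $(W;A,A')$ be a compact cobordism equipped with an extension $W\to Y$ of $u$. Suppose that $W$ has strong deformation retractions onto $A$ and onto $A'$ of diameter less than $\delta$. Then there is a homeomorphism $w:A\times[0,1]\to W$ of diameter less than $\varepsilon$ with $w(x,0)=x$.
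\end{theo}

In Quinn's language, a $UV^1$ map is $(\delta,1)$-connected for every $\delta$ (see~\cite{La}). The local fundamental group over $Y$ is the constant group $\pi_1(P)$, and his hypothesis $Wh(\pi_1(P)\times\ZZ^k)=0$ holds by~\cite{BHS}.

A {\em pseudoisotopy} of $M$ is a homeomorphism of $M\times[0,1]$ which is the identity on $M\times\{0\}$. Its {\em end} is its restriction to $M\times\{1\}$. Its size is measured through the projection to $M$.

\begin{theo}[\cite{Q4}]
\label{pseudo}
Let $Y$ and $Z$ be finite simplicial complexes, and let $M\subset Y\times Z$ be a union of products of simplices which is a closed manifold of dimension at least $6$. Suppose that the fibres of the projection $M\to Y$ are simply connected. For every $\varepsilon>0$ there is $\delta>0$ such that the end of any pseudoisotopy of $M$ of size less than $\delta$ is isotopic to the identity through homeomorphisms of size less than $\varepsilon$.
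\end{theo}

This is the controlled form of Cerf's theorem~\cite{Ce}. The projection is a stratified system of fibrations, and the obstruction group of~\cite{Q4} vanishes because the fibres are simply connected. If $V(f)$ is normal and $n\geq 4$, Lemma~\ref{uv} shows that the theorem applies to $\pi:M\to Y$. By~(\ref{approx}) its conclusion then holds also for $\sigma:F\to Y$.

\subsection{Small isomorphisms}
\label{setting}
Let $n\geq 4$ and let $f$ and $g$ be reduced germs, with $V(f)$ normal. Let $h:(X_f,Y_f)\to(X_g,Y_g)$ be a homeomorphism. On $X=X_f$ we have two functions with zero set $Y$, namely $p=p_f$ and $q:=p_g\circ h$.

Since $V(f)$ is irreducible we have $H^1(X\setminus Y;\ZZ)\cong\ZZ$. The argument of a reduced equation has degree one on a meridian, so both $\arg p$ and $\arg q$ generate this group. After replacing $q$ by $\overline q$ if necessary, we may assume that they are homotopic.

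Lemma~\ref{transport} holds for $q$ as well. We take the same $r_0$ and denote the corresponding objects by $N'$, $E'$, $E'(r)$, $F'$, $\rho'$ and $\sigma'$. Sizes in $E'$ are taken with respect to $\sigma'$.

\begin{lema}
\label{tubes}
For every $\gamma>0$ there is a homeomorphism $H:E\to E'$ of size less than $\gamma$ such that $\arg q\circ H$ is homotopic to $\arg p$.
\end{lema}
\begin{proof}
By Lemma~\ref{uv}, Theorem~\ref{hcob} applies to $(\sigma,\arg p):E\to Y\times\SSS^1$. Let $\delta$ correspond to $\varepsilon=\gamma/2$, and take $\gamma_1<\min\{\delta/4,\gamma/2\}$. Both $\sigma$ and $\sigma'$ are the identity on $Y$. So we can choose radii $r'$, $r$, $r''$ smaller than $r_0$ such that
\[\{|q|\leq r'\}\subset\{|p|<r\}\subset\{|p|\leq r\}\subset\{|q|\leq r''\}\subset N\]
and $d(\sigma,\sigma')<\gamma_1$ on $\{|q|\leq r''\}$. The set
\[W:=\{|p|\leq r,\ |q|\geq r'\}\]
is a compact cobordism between the bicollared hypersurfaces $E(r)$ and $E'(r')$. We identify $E(r)$ with $E$ by $\rho$, and we control $W$ by $\sigma$.

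To deform $W$ onto $E(r)$, push it outwards along the rays of $p$. Compose this homotopy with the retraction $\{0<|p|\leq r\}\to W$ which sends a point with $|q|<r'$ along its $q$-ray to $E'(r')$. The push preserves $\sigma$ and the retraction preserves $\sigma'$, so the tracks have diameter at most $4\gamma_1$.

To deform $W$ onto $E'(r')$, push it inwards along the rays of $q$. Compose with the retraction $\{r'\leq|q|\leq r''\}\to W$ which sends a point with $|p|>r$ along its $p$-ray to $E(r)$. The same bound holds.

Theorem~\ref{hcob} gives a product structure $w$ of diameter less than $\gamma/2$. Put $H(x):=\rho'(w(x,1))$. Its size is less than $\gamma$. It is homotopic in $X\setminus Y$ to the inclusion of $E$, which proves the last assertion.
\end{proof}

The next argument is the classical one for the uniqueness of a fibration over the circle with simply connected fibre, carried out with control.

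\begin{prop}
\label{fibred}
For every $\eta>0$ there is a fibred homeomorphism $E\to E'$ of size less than $\eta$.
\end{prop}
\begin{proof}
Let $\delta_2$ be given by Theorem~\ref{pseudo} for $\sigma:F\to Y$ and $\varepsilon=\eta/2$. Take $\varepsilon_1<\min\{\delta_2,\eta\}/8$. Let $\delta_1$ be given by Theorem~\ref{hcob} for $\sigma:F\to Y$, with $P$ a point and $\varepsilon=\varepsilon_1$. Take $\gamma<\min\{\delta_1/8,\varepsilon_1\}$, and choose $H$ as in Lemma~\ref{tubes}.

Let $\tilde E$ and $\tilde E'$ be the infinite cyclic covers induced by $\RR\to\SSS^1$, with their projections $t$ and $t'$ to $\RR$. The map $H$ lifts to a homeomorphism between them which commutes with the covering translation $\tau$. We use it to identify $\tilde E'$ with $\tilde E$. Then $d(\sigma,\sigma')<\gamma$ on $\tilde E$. The function $t-t'$ is invariant under $\tau$, so $|t-t'|<L$ for some integer $L$. We identify $F$ with $\{t=0\}$ and $F'$ with $\{t'=0\}$.

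Now choose flows $\Theta$ on $E$ and $\Theta'$ on $E'$ as in Lemma~\ref{transport}, of size less than $\gamma$ for times of absolute value at most $2L$. Their lifts commute with $\tau$ and increase $t$ and $t'$, respectively, at unit speed. For such times $\Theta'$ changes $\sigma$ by less than $3\gamma$. The monodromies are
\[T:=\tau^{-1}\Theta_1:F\to F,\qquad T':=\tau^{-1}\Theta'_1:F'\to F'.\]

The set $W:=\{t\geq 0,\ t'\leq L\}$ is a compact cobordism between $F$ and $\tau^LF'$. On it we have $t<2L$ and $t'>-L$. To deform $W$ onto $F$, flow down along $\Theta$ until $t=0$. Compose with the retraction $\{0\leq t\leq 2L\}\to W$ which sends the points with $t'>L$ down along $\Theta'$ to $\{t'=L\}$. To deform $W$ onto $\tau^LF'$, flow up along $\Theta'$ until $t'=L$. Compose with the retraction $\{|t'|\leq L\}\to W$ which sends the points with $t<0$ up along $\Theta$ to $F$. All the flow times are at most $2L$, so the tracks of both deformations have diameter at most $8\gamma$.

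Theorem~\ref{hcob} gives a product structure $w:F\times[0,1]\to W$ of diameter less than $\varepsilon_1$. The homeomorphism
\[\varphi:F\to F',\qquad\varphi(x):=\tau^{-L}w(x,1),\]
has size at most $2\varepsilon_1$.

We compare the monodromies by decomposing a larger cobordism in two ways:
\[\{t\geq 0,\ t'\leq L+1\}=W\cup\{L\leq t'\leq L+1\}=\{0\leq t\leq 1\}\cup\tau W.\]
The decompositions give two parametrisations of it by $F\times[0,2]$:
\[e_1(x,s):=\begin{cases}w(x,s)&s\leq 1\\ \Theta'_{s-1}w(x,1)&s\geq 1\end{cases}\qquad
e_2(x,s):=\begin{cases}\Theta_sx&s\leq 1\\ \tau w(Tx,s-1)&s\geq 1.\end{cases}\]
They satisfy $e_1(x,2)=\tau^{L+1}T'\varphi(x)$ and $e_2(x,2)=\tau^{L+1}\varphi T(x)$. The points $\sigma e_1(x,s)$ and $\sigma e_2(x,s)$ lie within $4\varepsilon_1$ and $2\varepsilon_1$ of $\sigma(x)$, respectively. Therefore $e_2^{-1}e_1$ is a pseudoisotopy of $F$ of size less than $\delta_2$, with end
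\[\kappa:=T^{-1}\varphi^{-1}T'\varphi.\]

By Theorem~\ref{pseudo} there is an isotopy $\kappa_s$ from the identity to $\kappa$ through homeomorphisms of size less than $\eta/2$. The path $\varphi_s:=\varphi\kappa_s^{-1}$ goes from $\varphi$ to $T'^{-1}\varphi T$. Hence the formula
\[\Theta_s(x)\longmapsto\Theta'_s(\varphi_s(x)),\qquad x\in F,\quad 0\leq s\leq 1,\]
defines a fibred homeomorphism $E\to E'$. Its size is at most $\eta/2+2\varepsilon_1+2\gamma<\eta$.
\end{proof}

\section{Right equivalence}
\label{secright}

The homeomorphisms given by Proposition~\ref{fibred} for different values of $\eta$ need not be isotopic. Proposition~\ref{squeeze} allows us to correct them so that they are.

\begin{theo}
\label{main}
Let $f,g:(\CC^n,O)\to(\CC,0)$ be reduced holomorphic germs, with $n\geq 4$ and $V(f)$ normal. Let $h$ be a germ of homeomorphism of $(\CC^n,O)$ taking $V(f)$ to $V(g)$. Then there is a germ of homeomorphism $\Phi$ of $(\CC^n,O)$, equal to $h$ on $V(f)$, such that
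\[g\circ\Phi=f\qquad\text{or}\qquad\overline g\circ\Phi=f.\]
The first equality holds if $h$ preserves the orientation of the meridians, and the second if it reverses it.
\end{theo}
\begin{proof}
Extend $h$ by Lemma~\ref{global} and use the notation of~\ref{setting}. Choose a sequence $\delta_k\leq 1/(180C^2)$ decreasing to $0$. We construct fibred homeomorphisms $\Phi_k:E\to E'$ of size less than $\delta_k/2$, together with isotopies between consecutive ones.

Proposition~\ref{fibred} provides $\Phi_1$. Given $\Phi_k$, use it again to choose a fibred homeomorphism $\Lambda:E\to E'$ of size less than $\delta_{k+1}/4$. Then $\Lambda^{-1}\Phi_k$ has size less than $\delta_k$. By Proposition~\ref{squeeze} it is isotopic to a fibred homeomorphism $\Psi$ of size less than $\delta_{k+1}/4$. Put $\Phi_{k+1}:=\Lambda\Psi$. Composing the isotopy with $\Lambda$, we join $\Phi_k$ to $\Phi_{k+1}$ through fibred homeomorphisms of size at most $5C^2\delta_k$.

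Concatenating these isotopies we obtain a continuous family of fibred homeomorphisms $\phi_r:E\to E'$, with $r\in(0,r_0]$, whose sizes tend to $0$ with $r$. Define $\phi:N\to N'$ to be the identity on $Y$, and on $N\setminus Y$ by the conditions
\[|q(\phi(x))|=|p(x)|,\qquad \rho'(\phi(x))=\phi_{|p(x)|}(\rho(x)).\]
This is a bijection, continuous on $N\setminus Y$, and $q\circ\phi=p$.

Let $x_k\in N\setminus Y$ converge to $y\in Y$. Then $\sigma(x_k)\to y$, and since the sizes tend to $0$ we also have $\sigma'(\phi(x_k))\to y$. Any limit point $y'$ of the sequence $\phi(x_k)$ lies in $Y$, because $q(\phi(x_k))\to 0$. Hence $y'=\sigma'(y')=y$. So $\phi$ is continuous, and it is a homeomorphism because $N$ is compact. Both $N$ and $N'$ are neighbourhoods of $Y$. The germ of $h\circ\phi$ at the pole is the required $\Phi$.
\end{proof}

We turn to hypersurfaces which need not be normal. Let $f$ and $g$ be reduced. Call a germ of homeomorphism $h$ taking $V(f)$ to $V(g)$ {\em coherent} if $\arg(g\circ h)$ is homotopic to $\arg f$ or to $-\arg f$ on the complement of $V(f)$ in a small ball. As we saw in~\ref{setting}, this is automatic when $V(f)$ is irreducible.

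\begin{theo}
\label{stable}
Let $f$ and $g$ be reduced germs in $n\geq 3$ variables. Suppose that a coherent homeomorphism takes $V(f)$ to $V(g)$. Then, for every $k\geq 2$, the germ $f(x)+z^k$ is topologically right equivalent to $g(x)+z^k$ or to its conjugate.
\end{theo}
\begin{proof}
The critical set of $f+z^k$ has dimension at most $n-2=(n+1)-3$, so this germ defines a normal hypersurface. By Theorem~\ref{main} it is enough to prove that $f+z^k$ and $g+z^k$ have the same embedded topological type. For isolated singularities this is Neumann's description of the cyclic suspension~\cite{Ne}. Here is a direct argument.

Let $q$ be $g\circ h$ or its conjugate, chosen so that $\arg q$ is homotopic to $\arg f$ on $U\setminus V(f)$, where $U$ is a small open ball. Then $q=e^uf$ for a continuous function $u:U\setminus V(f)\to\CC$. Put
\[R(x):=2\max\{|f(x)|,|q(x)|\}^{1/k}.\]
For $x\notin V(f)$ let $\lambda_x$ be the continuous function on $\CC$ which equals $1$ for $|z|\leq|f(x)|^{1/k}$, equals $0$ for $|z|\geq R(x)$, and is affine in $\log|z|$ in between. Define
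\[\omega_x(z):=z\exp\big(\lambda_x(z)u(x)/k\big).\]
On the intermediate annulus $\log|\omega_x|$ is an affine function of $\log|z|$, which increases from $\log|q(x)|^{1/k}$ to $\log R(x)$. Hence $\omega_x$ is a homeomorphism of $\CC$ supported in $D_{R(x)}$. It takes the roots of $f(x)+z^k$ to those of $q(x)+z^k$.

For $x\in V(f)$ let $\omega_x$ be the identity. Since $R$ is continuous and vanishes on $V(f)$, the map $(x,z)\mapsto(x,\omega_x(z))$ is a homeomorphism of $U\times\CC$. It takes $V(f+z^k)$ to the zero set of $q+z^k$. The latter is taken to $V(g+z^k)$ by $(x,z)\mapsto(h(x),z)$ or by $(x,z)\mapsto(h(x),\overline z)$.
\end{proof}

\section{Examples}
\label{secexamples}

We give two situations in which the zero sets are easier to compare than the functions, and one which shows that Theorem~\ref{main} cannot hold as stated for all reduced germs.

\begin{example}
Let $f$ and $g$ be reduced homogeneous polynomials in $n\geq 4$ variables, and suppose that $f$ defines a normal hypersurface of $\PP^{n-1}$. If a homeomorphism of $\PP^{n-1}$ takes the hypersurface of $f$ to that of $g$, then the germ of $f$ at the origin is topologically right equivalent to that of $g$ or $\overline g$.
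\end{example}

Indeed, the homeomorphism acts on $H^2(\PP^{n-1};\ZZ)$ by $\pm 1$, so it lifts to a homeomorphism of the total space $\SSS^{2n-1}$ of the Hopf bundle. The cone $h$ over this lift takes $V(f)$ to $V(g)$. The critical set of $f$ has dimension at most $n-3$, and Theorem~\ref{main} applies. The quotient $(g\circ h)/f$ need not be bounded near $V(f)$, so in general the equivalence cannot be obtained by rescaling $h$ along the lines through the origin.

\begin{example}
Let $f$, $g$ and $h$ be as in Theorem~\ref{main}, and suppose that $h$ preserves the orientation of the meridians. For every holomorphic germ $P:(\CC\times\CC^m,O)\to(\CC,0)$, the germs $P(f(x),y)$ and $P(g(x),y)$ are topologically right equivalent.
\end{example}

The equivalence is $(x,y)\mapsto(\Phi(x),y)$. In particular, for any germ $u(y)$ vanishing at the origin, the right equivalence classes of $f(x)+u(y)$ and $f(x)u(y)$ depend on $f$ only through the embedded topological type of $V(f)$ with its oriented meridian.

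\begin{example}
Let $f=g=x_1x_2$ and $h(x_1,\ldots,x_n)=(x_1,\overline{x}_2,x_3,\ldots,x_n)$. No homeomorphism $\Phi$ with $f\circ\Phi=f$ or $\overline f\circ\Phi=f$ agrees with $h$ on $V(f)$.
\end{example}

Such a $\Phi$ would act with the same sign on the meridians of the two components, and hence with the same sign on their complex orientations. But $h$ preserves the orientation of $\{x_2=0\}$ and reverses that of $\{x_1=0\}$. This homeomorphism is not coherent, so it has no bearing on the question in the introduction.

\end{document}
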